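\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\KL}{\mathrm{KL}}

\begin{document}
\title{Optimal Memory for Interactive Coding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how much memory is needed to protect a conversation against adversarial errors. If an $n$-round protocol runs in $m\ge\log n$ bits of memory, known constant-rate coding schemes simulate it in $O(m\log n)$ bits. Whether the logarithmic overhead is necessary has been open.

\smallskip
We show that it is. For $100\log n\le m=o(n)$, every constant-rate coding scheme that tolerates a constant fraction of errors needs $\Omega(m\log\frac nm)$ bits of memory. This holds even for schemes that are randomized, adaptive, computationally unbounded, and only required to list decode.

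\smallskip
We also give matching constant-rate schemes at the optimal error rates: $O(m\log\frac nm)$ bits suffice for non-adaptive unique decoding at every error rate below $1/4$, and for list decoding at every error rate below $1/2$.

\smallskip
The lower bound follows from a general reduction. Every robust protocol with little memory can be turned into a noiseless protocol with far fewer rounds.
\end{abstract}

\section{Introduction}

An interactive coding scheme takes an $n$-round protocol $\Pi$ designed for a perfect channel and produces an $N$-round protocol $\Pi'$ that reaches the same outcome even if an adversary alters $\rho N$ transmissions. Schulman~\cite{Sch96} showed that $N=O(n)$ is compatible with a constant error rate $\rho$. Braverman and Rao~\cite{BR11} reached every $\rho<1/4$, which is optimal when the order of speaking is fixed. Following the efficient schemes of~\cite{BK12,BN13}, Ghaffari and Haeupler~\cite{GH14} showed that this error rate, linear communication and near-linear running time can be had together. They did the same for list decoding, where the threshold is $1/2$~\cite{GHS14,BE14}. Noise therefore costs very little communication or time.

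These schemes remember the whole conversation, although $\Pi$ itself may need only $m\ll n$ bits of memory. The question of what noise costs in \emph{memory} was raised in a manuscript of Haeupler and Resch~\cite{HR18}, later withdrawn and superseded by~\cite{FHRW24}. Schemes using $O(m\log n)$ bits, for $m\ge\log n$, were given by Chan, Liang, Polychroniadou and Shi~\cite{CLPS20} for oblivious noise. For adversarial noise they were given by Efremenko, Haeupler, Kalai, Kol, Resch and Saxena~\cite{EHK23} and by Fathollahi, Haeupler, Resch and Wootters~\cite{FHRW24}. All of them are designed for small error rates, and all of them store about $\log n$ earlier states of $\Pi$ to which the parties can rewind. Both \cite{HR18} and \cite{FHRW24} ask whether the factor $\log n$ can be avoided, and suggest that it cannot. To our knowledge, no superconstant lower bound on this factor was known. The difficulty is that a general scheme need not store states of $\Pi$, or rewind at all.

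Our main result answers the question, with no assumption on how the scheme works.

\begin{theorem}\label{thm:lower}
There is a constant $c>0$ such that the following holds. Let $n=2km$ with $k\ge4$ and $m\ge100\log n$. There is an $n$-round protocol $\Pi$ with memory $2m$ and the following property. Let $R\ge2$ and $0<\rho<1$. Let $\Pi'$ be a randomized $N$-round protocol over an alphabet $\Sigma$, with $2\le|\Sigma|\le n$ and $N\log|\Sigma|\le Rn$, that robustly simulates $\Pi$ against error rate $\rho$ with failure probability at most $1/2$. Then $\Pi'$ uses memory
\[
M\ \ge\ \frac{c\,m\log(n/m)}{\log R\cdot\log(R/\rho)}-m .
\]
This remains true if $\Pi'$ is adaptive and only list decodes, with list size at most $2^{m/4}$.
\end{theorem}

For constant $R$ and $\rho$, and $m\le n^{0.99}$, the bound is $\Omega(m\log n)$. So the memory used in~\cite{EHK23,FHRW24} is optimal. Even a polylogarithmic communication overhead saves at most a factor $O((\log\log n)^2)$.

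Our second result shows that this much memory suffices all the way up to the optimal error rates.

\begin{theorem}\label{thm:upper}
Fix $\eps>0$, and let $\Pi$ be an $n$-round protocol with memory $m$, where $\log n\le m\le n/2$. There are randomized non-adaptive simulations of $\Pi$ with
\begin{itemize}
\item[(A)] unique decoding against error rate $\frac14-\eps$;
\item[(B)] list decoding with constant list size against error rate $\frac12-\eps$.
\end{itemize}
Both use a constant-size alphabet, $O(n)$ rounds and memory $O(m\log\frac nm)$, and fail with probability at most $1/n$.
\end{theorem}

Together the theorems describe a threshold for constant-rate non-adaptive coding, when $m$ is at least a large constant times $\log n$ and $m=o(n)$. With $o(m\log\frac nm)$ bits no constant error rate can be tolerated. With $O(m\log\frac nm)$ bits, every error rate below $1/4$ can be tolerated, just as with unlimited memory.

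\begin{remark}
The adversary in Theorem~\ref{thm:lower} is the standard one: it is computationally unbounded and sees the communication, and the parties share no secret. The theorem gives nothing once $R$ reaches $2^{\Theta(\sqrt{\log n})}$. We do not know the optimal memory for such large communication overheads.
\end{remark}

\subsection{Techniques}

\subsubsection{Robust Protocols with Little Memory Can Be Parallelized}
We never try to interpret what a party stores. The adversary cuts the parties off from each other for $r$ rounds and feeds each of them symbols that maximize the entropy of its memory. We call this \emph{flooding}. The entropy it can reach is at most $M$, so it cannot grow much from one value of $r$ to the next for very long. Where it hardly grows, flooding erases almost everything the parties learned during a period much longer than $r$.

What the parties say after such a flood can therefore be computed without waiting for that period to end. We schedule floods so that this applies to almost all of the conversation. The attacked execution can then be generated in few rounds, and by robustness it still produces the right answer. For pointer chasing this is impossible.

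Three ingredients are classical: the optimality condition for maximum entropy~\cite{Csi75}, rejection sampling in which each party tests its own factor of a likelihood ratio (as in~\cite{BW12}), and the round lower bound for pointer chasing~\cite{NW93}. We prove the versions that we use.

\subsubsection{Checkpoints with Lifetimes}
As in the boosting of~\cite{GH14}, our schemes protect short blocks by a list decoder and extend the deepest point known to both parties. We also use the confidence-weighted majority of~\cite{GH14} and the chained hashes of~\cite{CLPS20}. Keeping a few checkpoints at every scale goes back to~\cite{H14,HR18}.

The new problem is to decide what to forget when almost everything a party hears may be forged. We give each checkpoint a lifetime, and allow each block to renew only two checkpoints at each scale of lifetime. This caps the memory whatever the adversary does. A covering argument shows that a small constant fraction of good blocks is still enough to finish.

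\section*{Organization}
Section~\ref{sec:settings} defines the setting, and Section~\ref{sec:warm} explains the attack informally for deterministic protocols. Section~\ref{sec:reduction} proves the reduction, and Section~\ref{sec:scheme} presents the coding scheme. Section~\ref{sec:end} derives Theorems~\ref{thm:lower} and~\ref{thm:upper}.

\section{Interactive Coding Settings with Bounded Memory}\label{sec:settings}

Logarithms are to base two. Alice and Bob hold inputs $x$ and $y$. A protocol has \emph{memory} $M\ge1$ if each party carries a state in $\{0,1\}^M$ from one round to the next, starting from a fixed state. What a party sends, and how it updates its state on receiving a symbol, may depend arbitrarily on its state, its input, the round number and fresh private coins. Apart from the coins and the free clock, this is the model of~\cite{HR18}, which builds on~\cite{BCP13}. \emph{Time} $t$ is the moment after round $t$. A party's \emph{view} is the sequence of symbols it has sent and received.

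In a \emph{non-adaptive} protocol the speaker of each round is fixed in advance. In an \emph{adaptive} protocol~\cite{GHS14} each party decides whether to send or listen. If both send, nothing is delivered, and if both listen, the adversary chooses what they hear at no cost. Against \emph{error rate} $\rho$, an adversary that knows the inputs and sees the communication may alter $\rho N$ transmissions. It sees neither the states nor the coins.

\paragraph{Robust simulation.}
The original protocol $\Pi$ is deterministic, binary and alternating. Its \emph{outcome} for a party is that party's final state. A protocol $\Pi'$ \emph{robustly simulates} $\Pi$ with failure probability $p$ if, for all inputs and adversaries, both parties output their outcome with probability at least $1-p$. In \emph{list decoding} each outputs a list that must contain the outcome. Our schemes compute the output from their final state. Our lower bound even allows the output to depend on the party's input, entire view and all its coins.

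\paragraph{Duplex form.}
For the lower bound we let both parties send and receive a symbol in every round. A round is \emph{clean} if both symbols arrive unchanged, and each other round counts as one error. This covers both models above. Add a symbol ``listen'' to the alphabet, let a sending party ignore what it receives, and let a listening party read ``listen'' as a fixed symbol. An attack on the duplex form is then an attack on the original protocol with no more errors.

The \emph{history} $F_t$ consists of both inputs and both views at time $t$. The adversaries we construct use only $F_t$ and fresh coins to decide whether to leave round $t+1$ alone and, if not, which symbols to deliver.

\begin{observation}\label{obs:product}
Given $F_t$, the past coins of Alice and Bob are independent. The conditional law of Alice's coins, and hence of her state, depends only on $x$ and her view. The same holds for Bob.
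\end{observation}
\begin{proof}
The probability of given coins and views is a product of three factors. One involves only Alice's input, coins and view, one involves only Bob's, and the adversary's factor involves only $F_t$.
\end{proof}

\paragraph{Exchanges.}
We compare $\Pi'$ with noiseless protocols that have unlimited memory and proceed in \emph{exchanges}. In an exchange the parties simultaneously send one long message each.

\begin{observation}\label{obs:chunk}
Given the views so far, $w$ further clean rounds of any duplex protocol can be sampled in one exchange, in which each party sends at most $|\Sigma|^w$ symbols.
\end{observation}
\begin{proof}
Each party samples and sends its answers to all sequences of fewer than $w$ received symbols. Each answer is drawn from its conditional law given the party's input and the correspondingly extended view. The two tables determine the transcript.
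\end{proof}

\section{Warm Up: Flooding a Deterministic Protocol}\label{sec:warm}

This section is informal and is not used in the proofs. Suppose Alice is deterministic. Let $B(t,e)$ be the set of states into which she can be driven by time $e$, starting from her actual state at time $t$. If $t_0\le t\le e$, then $B(t,e)\subseteq B(t_0,e)$.

Consider the scales $r=1,K,K^2,\dots$. The average of $\log|B(t,t+r)|$ over $t$ lies between $0$ and $M$. So if $M\ll b\log_K N$, then for most times $t$ and most scales $r$,
\[
|B(t_0,e)|\le 2^b\,|B(t,e)|,\qquad\text{where } e=t+r \text{ and } t_0=e-Kr .
\]
At such a time, let the adversary spend $r$ errors to drive Alice to a uniformly random state of $B(t,e)$, and treat Bob in the same way. Then let it leave the channel alone for about $r/\rho$ rounds, to stay within its budget.

Already at time $t_0$, each party could have drawn a little more than $2^b$ random states from its set $B(t_0,e)$. The parties could then have run the quiet period from all pairs of these states in parallel. At time $t$, each only has to point to a sample that lies in its set $B(t,e)$. If $K\gg1/\rho$, these runs finish long before they are needed.

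Two things are missing. A randomized party hides its state, so sets must be replaced by distributions. The times at which no scale works must also be made very rare. The next section does both.

\section{Reducing Robust Protocols to Protocols with Few Rounds}\label{sec:reduction}

\subsection{Result}

\begin{theorem}\label{thm:speedup}
Let $\Pi'$ be a randomized $N$-round duplex protocol over $\Sigma$ with memory $M$, and let $0<\rho<1$. Let $D\ge1$ and $b\ge\max\{24,\log(N|\Sigma|)\}$ be integers. Put
\[
C=2^D,\qquad w=\lfloor b/\log|\Sigma|\rfloor,\qquad J=\lceil64M/b\rceil,
\]
and suppose that
\begin{equation}\label{eq:hyp}
N/w\ \ge\ (1000\,C/\rho)^{DJ}.
\end{equation}
Then there are an adversary making at most $\rho N$ errors, and a noiseless protocol with at most $200N/(Cw)$ exchanges of at most $2^{10b}$ bits each, with the following property. On every pair of inputs, the noiseless protocol gives each party a view, and the pair of views is within total variation distance $1/4$ of the pair of views in the attacked execution of $\Pi'$.
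\end{theorem}

Observation~\ref{obs:chunk} alone gives $\lceil N/w\rceil$ exchanges. The point is the additional factor $C$.

\subsection{Flooding}

Fix $x$, a view of Alice at time $t$, and a time $e\ge t$. A \emph{source} is a randomized process that, up to time $e$, chooses the symbol Alice receives in each round after seeing her view of the earlier rounds. Each source induces a law of her state at time $e$. Every source is a mixture of finitely many deterministic ones, so these laws form a polytope.

Let $Q^A_{t,e}$ be the law of maximum entropy in this polytope. To \emph{flood} Alice from $t$ to $e$ is to run a fixed source that induces $Q^A_{t,e}$. We let this source draw each symbol from its conditional law given the view so far, so that it needs no memory of its own. Alice can compute all of this from $x$ and her view.

Define $Q^B_{t,e}$ in the same way. For $t_0\le t\le e$ put
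\[
h(t,e)=H(Q^A_{t,e})+H(Q^B_{t,e})\in[0,2M],\qquad
Z^A(t_0,t,e)=\KL\big(Q^A_{t,e}\,\big\|\,Q^A_{t_0,e}\big).
\]
Define $Z^B$ likewise, and let $Z=Z^A+Z^B$. These quantities are functions of $F_t$.

\begin{lemma}\label{lem:entropy}
Under any adversary of the form described in Section~\ref{sec:settings},
\[
\E\big[Z(t_0,t,e)\mid F_{t_0}\big]\ \le\ h(t_0,e)-\E\big[h(t,e)\mid F_{t_0}\big].
\]
\end{lemma}
\begin{proof}
Condition on $F_{t_0}$, and write $Q=Q^A_{t_0,e}$ and $P=\E[Q^A_{t,e}]$. By Observation~\ref{obs:product}, a source can imitate Bob and the adversary until time $t$ and then flood Alice. So $P$ lies in the polytope over which $Q$ maximizes entropy.

The right derivative of $H((1-\theta)Q+\theta P)$ at $\theta=0$ is $\sum_a(P(a)-Q(a))\log\frac1{Q(a)}$. (It is $+\infty$ if $P$ has mass outside the support of $Q$.) This derivative cannot be positive, so $\sum_aP(a)\log\frac1{Q(a)}\le H(Q)$. Therefore
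\[
\E[Z^A]=\sum_aP(a)\log\frac1{Q(a)}-\E[H(Q^A_{t,e})]\le H(Q)-\E[H(Q^A_{t,e})].
\]
Add the same inequality for Bob.
\end{proof}

\subsection{The Attack}

\paragraph{Parameters and structure.}
Let
\[
\lambda=\lceil80/\rho\rceil,\qquad K=C\lambda+1,\qquad c_i=w\,(8K^J)^i\quad(0\le i\le D).
\]
Since $8K\le1000C/\rho$, condition~\eqref{eq:hyp} gives $c_D\le N$. Pad $\Pi'$ with idle rounds to a length $N'\le2N$ that is divisible by $c_D$. A \emph{cell of level $i$} is the interval between two consecutive multiples of $c_i$. For $i\ge1$ it consists of $8K^J$ \emph{subcells} of level $i-1$.

For a time $t$ and a length $r$ we always write
\[
e=t+r,\qquad t_0=e-Kr=t-C\lambda r .
\]
The pair $(t,r)$ is \emph{narrow} if $Z^A(t_0,t,e)\le b/8$ and $Z^B(t_0,t,e)\le b/8$.

\paragraph{Predictions.}
Fix $(t,r)$ and $F_t$. Let $\tau=((\alpha_1,\beta_1),\dots,(\alpha_z,\beta_z))$ be a possible transcript of $z\le\lambda r$ clean rounds starting at time $e$. Let $\pi^A(\tau)$ be the probability that Alice, started in a state drawn from $Q^A_{t,e}$ and fed the symbols $\beta_i$, sends the symbols $\alpha_i$. Define $\pi_0^A(\tau)$ in the same way from $Q^A_{t_0,e}$. Both are products of conditional probabilities for the successive $\alpha_i$, which we take to be uniform after a prefix of probability zero.

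Alice's \emph{prediction} is the smoothed strategy
\[
\tilde\pi^A(\tau)=\prod_{i\le z}\Big(\big(1-\tfrac1N\big)\,\pi_0^A(\alpha_i\mid\tau_{<i})+\tfrac1{N|\Sigma|}\Big).
\]
She knows it already at time $t_0$. Let $\Lambda^A=\pi^A/\tilde\pi^A$, and define the same objects for Bob. We will have $\lambda r\le N$, so $\tilde\pi^A\ge\pi_0^A/4$. One more round multiplies $\Lambda^A$ by at most $N|\Sigma|\le2^b$.

\paragraph{Episodes.}
An \emph{episode} $(t,r)$ in a cell of level $i$ has three parts.
\begin{enumerate}
\item Flood both parties, independently, from time $t$ to time $e$.
\item Leave the channel alone. Stop as soon as the transcript $\tau$ since time $e$ has length $\lambda r$ or satisfies $\max\{\Lambda^A(\tau),\Lambda^B(\tau)\}>2^b$.
\item Deliver a fixed symbol to both parties until the time is a multiple of $c_{i-1}$.
\end{enumerate}
When part 2 stops, both ratios are at most $2^{2b}$.

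\paragraph{Schedule.}
The adversary \emph{enters} the cells of level $D$ one after another. When it enters a cell of level $0$, it leaves those $w$ rounds alone.

Suppose it enters a cell of level $i\ge1$ that starts at time $u$. Put $r_j=K^jc_{i-1}$ for $0\le j\le J$, so that the cell has length $8r_J$. Call the starting time $t$ of a subcell \emph{interior} if $u+r_J\le t<u+7r_J$. Beginning with $t=u$, the adversary repeats the following until the cell ends.
\begin{itemize}
\item If $t$ is interior and $(t,r_j)$ is narrow for some $j<J$, run the episode $(t,r_j)$ for the least such $j$.
\item Otherwise enter the subcell that starts at $t$.
\end{itemize}
For interior $t$ and $j<J$ we have $t_0\ge u$. The episode ends inside the cell, because $(\lambda+1)r_j\le r_J$.

The execution is thus divided into \emph{steps}, each of which is an episode or an entered cell of level $0$. For now we ignore the error budget.

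\subsection{Analysis of the Attack}

\begin{lemma}\label{lem:budget}
The attack makes more than $\rho N$ errors with probability at most $1/10$.
\end{lemma}
\begin{proof}
Condition on a history $F_t$ at which an episode $(t,r)$ starts. If part 2 were never stopped early, its transcript would have law $P=\pi^A\pi^B$. Compare this with the law $P'=\tilde\pi^A\pi^B$. By $\tilde\pi^A\ge\pi_0^A/4$ and data processing,
\[
\KL(P\|P')\le\KL(\pi^A\pi^B\|\pi_0^A\pi^B)+2\le Z^A+2\le b/8+2 .
\]
Let $\mathcal E$ be the event that some prefix has $\Lambda^A>2^b$. Summing over the minimal such prefixes gives $P'(\mathcal E)\le2^{-b}$. Data processing for the indicator of $\mathcal E$ then gives $\KL(P\|P')\ge bP(\mathcal E)-1$. Hence $P(\mathcal E)\le\frac18+\frac3b\le\frac14$.

The same holds for Bob. So with probability at least $1/2$ the episode lasts at least $\lambda r$ rounds. Episodes are disjoint, so the expected sum of $\lambda r/2$ over all episodes is at most $N'$. An episode makes at most $r+c_{i-1}\le2r$ errors. The expected number of errors is therefore at most $4N'/\lambda\le\rho N/10$, and Markov's inequality applies.
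\end{proof}

\begin{lemma}\label{lem:steps}
The expected number of steps is at most $3N'/(Cw)$.
\end{lemma}
\begin{proof}
Condition on a history $F_u$ at which a cell of level $i\ge1$ is entered. We show that, in expectation, at most half of its subcells are entered.

All sums over $t$ below range over the $6K^J$ interior times, whether or not an episode is in progress at $t$. Let $S_j=\sum_t\E\,h(t,t+r_j)$, and let $Z_j(t)=Z(t_0,t,e)$ for $r=r_j$. For this $r$ we have $e=t_0+r_{j+1}$, and $t_0$ lies $K^{j+1}-K^j$ subcells before $t$. Since $0\le h\le2M$, Lemma~\ref{lem:entropy} gives
\[
\sum_t\E Z_j(t)\ \le\ \sum_t\E\,h(t_0,t_0+r_{j+1})-S_j\ \le\ S_{j+1}-S_j+2M(K^{j+1}-K^j).
\]
Summing over $j<J$, we get
\[
\sum_t\sum_{j<J}\E Z_j(t)\le S_J+2MK^J\le14MK^J.
\]
If no pair $(t,r_j)$ is narrow, then $\sum_jZ_j(t)>Jb/8\ge8M$. The expected number of such interior times is therefore at most $2K^J$. Another $2K^J$ subcells do not start at an interior time. So in expectation at most $4K^J$ of the $8K^J$ subcells are entered.

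By induction, the entered cells of level $i$ have expected total length at most $2^{i-D}N'$. Every step starts at the start of a subcell of an entered cell. As $c_{i-1}\ge8^{i-1}w$, the expected number of steps is at most $\sum_{i=1}^D2^{i-D}N'/c_{i-1}\le3N'/(Cw)$.
\end{proof}

\subsection{Simulating the Attacked Execution}

\begin{proof}[Proof of Theorem~\ref{thm:speedup}]
The noiseless protocol generates the attacked execution step by step. Each party holds its own view, and both know the schedule so far.

\paragraph{Background runs.}
Let $W=2^{6b}$. Consider every pair $(t,r)$ at which the schedule could place an episode. There are at most $N'^2$ such pairs. As soon as the views up to the corresponding time $t_0$ have been generated, the parties start $W$ independent clean runs of $\tilde\pi^A$ against $\tilde\pi^B$, each of length $\lambda r$.

These runs proceed alongside everything else. By Observation~\ref{obs:chunk}, they finish within $\lambda r/w$ exchanges. They are consulted only if the episode $(t,r)$ takes place. So, given $F_t$, they are still independent, with law $\tilde\pi^A\tilde\pi^B$.

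\paragraph{Generating a step.}
At the start of a step, at time $t$, each party announces for every eligible $r$ whether its own divergence is at most $b/8$. This exchange determines the step. A cell of level $0$ is then generated in one more exchange, by Observation~\ref{obs:chunk}.

For an episode $(t,r)$, the parties wait until its background runs have finished. In one exchange, each announces for every run the first position at which its own ratio exceeds $2^b$. Both can now cut each run where part 2 of the episode would stop. In a second exchange, Alice accepts each cut run $\tau$ with probability $2^{-2b}\Lambda^A(\tau)$, and Bob accepts it with probability $2^{-2b}\Lambda^B(\tau)$. A given run is cut to $\tau$ and accepted by both with probability
\[
\tilde\pi^A(\tau)\tilde\pi^B(\tau)\cdot2^{-4b}\Lambda^A(\tau)\Lambda^B(\tau)=2^{-4b}\,\pi^A(\tau)\pi^B(\tau).
\]
So each run is accepted by both with probability exactly $2^{-4b}$, and the first such run has exactly the law of the transcript of part 2. If there is none, the parties abort. The probability that this happens in any episode is at most $N'\exp(-2^{2b})\le2^{-b}$.

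It remains to fill in the views $U^A$ and $U^B$ during the flood. Given $F_t$, the probability of $(U^A,U^B,\tau)$ factors as $p_A(U^A,\tau)\,p_B(U^B,\tau)$. Here $p_A$ is the probability that flooding Alice produces $U^A$ and that she then sends her half of $\tau$ when fed Bob's half, and $p_B$ is defined likewise. Each party knows its own factor, so it samples its part conditioned on $\tau$ without communication. Part 3 is also sampled locally.

\paragraph{Number of exchanges.}
Let step $a$ start at time $t_a$, and let $X_a$ be the number of exchanges used when it is complete, with $X_0=0$. We claim that
\[
X_a\le3a+\frac{t_a}{Cw}.
\]
Apart from waiting, a step takes at most three exchanges. Suppose step $a$ is an episode $(t_a,r)$. The views up to time $t_0$ were available either from the beginning or at the end of an earlier step that started before $t_0$. By induction, the background runs therefore finish by exchange
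\[
3(a-1)+\frac{t_0}{Cw}+\frac{\lambda r}{w}=3(a-1)+\frac{t_a}{Cw}.
\]
The same expression bounds $X_{a-1}$, and the claim follows.

By Lemma~\ref{lem:steps}, the expected number of exchanges is at most $10N'/(Cw)\le20N/(Cw)$. The parties abort if they would exceed $200N/(Cw)$ exchanges, which has probability at most $1/10$.

\paragraph{Message length and accuracy.}
We have $N'\le2^b$ and $|\Sigma|^w\le2^b$. The background runs therefore take at most $N'^2W\cdot2b2^b\le2b2^{9b}$ bits per exchange. The other messages take fewer than $2^{7b}$ bits, so the total is below $2^{10b}$.

Finally, let the adversary give up when it would exceed $\rho N$ errors. By Lemma~\ref{lem:budget}, this changes the execution with probability at most $1/10$. The total variation distance is at most $\frac1{10}+\frac1{10}+2^{-b}<\frac14$.
\end{proof}

\section{A Coding Scheme with Optimal Memory}\label{sec:scheme}

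We now build the scheme behind Theorem~\ref{thm:upper}. Constants may depend on $\eps$, which we take to be small. We use the following known result.

\begin{theorem}[{\cite{BE14}; see also \cite[Theorem 1.2(C) and Remark 1.3]{GH14}}]\label{thm:inner}
For every $\eps>0$ there is a constant $s_0$ such that every $\ell$-round binary protocol has a deterministic non-adaptive simulation with the following properties. It has $O(\ell)$ rounds over a constant-size alphabet, and both parties speak equally often. Each party outputs at most $s_0$ transcripts. If the error rate is at most $\frac12-\eps$, both lists contain the correct transcript.
\end{theorem}

Since this simulation is deterministic, a party can run it while remembering only its view, which has $O(\ell)$ bits.

\subsection{The Scheme}

\paragraph{Parameters and structure.}
Extend $\Pi$ beyond round $n$ by rounds in which the parties send zeros and keep their states. Cut it into \emph{blocks} of $\ell=2(m+\lceil\log n\rceil^2)$ rounds. Put
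\[
T=\big\lceil2\lceil n/\ell\rceil/\eps\big\rceil,\qquad L=2\lceil2/\eps\rceil,\qquad q=\lceil1/\eps\rceil,\qquad s=(qs_0)^2 .
\]
The scheme has $T$ \emph{meta-rounds}. Let $H_\sigma$ be the hash function that reads a string of $O(\ell)$ bits as a polynomial and evaluates it at a \emph{seed} $\sigma$ in a field of size $n^{O(1)}$.

Each party keeps a table of \emph{checkpoints}. A checkpoint consists of a \emph{label} of $O(\log n)$ bits, a state of that party in $\Pi$, and a \emph{lifetime}. The label includes a \emph{depth} $d$, counted in blocks, and the checkpoint is \emph{final} if $d\ell\ge n$. Initially both tables contain only the root, which has depth $0$, the initial state and infinite lifetime.

A checkpoint is \emph{common} if its label is in both tables. Its \emph{joint lifetime} is the smaller of its two lifetimes.

\paragraph{Choosing what to renew.}
Consider the tables at the start of meta-round $t$, and an integer $g\ge0$. To a common checkpoint of depth $d$ and joint lifetime $v$, assign the interval
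\[
[l,v],\qquad\text{where } l=\tfrac L2(g-d)-t .
\]
The interval is \emph{valid} if $v\ge2l$. We call $g$ \emph{secured} if the valid intervals cover all nonnegative integers. The root secures $g=0$. If $g$ is secured, then some interval contains $0$, so
\begin{equation}\label{eq:depth}
\text{some common checkpoint has depth at least } g-2t/L .
\end{equation}

Let $g_t$ be the largest secured value, and cover the integers from $L$ on greedily by its valid intervals. That is, start with $u_0=L$. Among the valid intervals containing $u_i$, let $[l_i,v_i]$ have the largest right end, and set $u_{i+1}=v_i+1$. Stop when the root is chosen. For every other chosen checkpoint, form a \emph{request} consisting of its label and the \emph{value} $v_i\ge L$.

The greedy choice forces $l_{i+2}>u_{i+1}$, and so $v_{i+2}\ge2l_{i+2}>2v_i$. The requests are therefore \emph{sparse}: each range $[2^jL,2^{j+1}L)$ contains at most two of their values.

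\paragraph{Communication in a meta-round.}
Let $\Gamma$ be the following noiseless protocol.
\begin{enumerate}
\item The parties exchange all their labels and lifetimes.
\item Alice announces the label of a deepest common checkpoint, called the \emph{parent}, and the requests defined above.
\item The parties run the next block of $\Pi$ from their states in the parent.
\item Alice sends a seed.
\end{enumerate}
By Lemma~\ref{lem:table} below, $\Gamma$ can be padded to a fixed length $O(\ell)$. The parent label, the requests and the transcript of the block together form a \emph{proposal}.

A meta-round consists of $q$ \emph{attempts}. Each attempt simulates $\Gamma$ by Theorem~\ref{thm:inner}, and Alice draws a fresh seed at its start. The tables do not change between attempts.

\paragraph{Updating the tables.}
A party \emph{accepts} a proposal from one of its lists if all of the following hold.
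\begin{itemize}
\item It holds the parent, and its own bits in the block are those that $\Pi$ prescribes from there.
\item Each request names a checkpoint that it holds, other than the root, and has a value between $L$ and the lifetime of that checkpoint at the start of the meta-round.
\item The requests are sparse.
\end{itemize}
For each request of value $v$ in an accepted proposal, the party raises the lifetime of the checkpoint to $v+L$, if it is smaller than that.

Next, for each accepted proposal from an attempt $i$ and each seed $\sigma$ decoded in a \emph{later} attempt $i'$, the party creates a checkpoint. (Alice uses only her true seed of attempt $i'$.) Its state is obtained by running the block from the parent, and its lifetime is $2L$. If the parent has depth $d$, the new label is
\[
\big(d+1,\ t,\ i',\ \sigma,\ H_\sigma(\text{parent label},\text{block})\big).
\]
Only one checkpoint is kept per label. Finally, all lifetimes decrease by one, and checkpoints with negative lifetime are deleted.

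In one meta-round a party accepts at most $s$ proposals, creates at most $s$ checkpoints, and raises each lifetime by at most $L$.

\subsection{Analysis}

\begin{lemma}\label{lem:table}
Whatever the adversary does, each table has $O(sL\log T)$ checkpoints at all times.
\end{lemma}
\begin{proof}
Consider a checkpoint other than the root that is held at the start of meta-round $t$. Let $r(u)$ be its lifetime at the start of meta-round $u$, whenever it exists then. Its \emph{scale} is the least $j\ge1$ such that, with $A=2^jL$, we have $r(u)<4A$ for all such $u\in[t-8A,t]$. Lifetimes are at most $L(T+2)$, so there are $O(\log T)$ scales. We show that each scale has $O(sL)$ checkpoints.

A checkpoint of scale $1$ was created, or raised by a request of value below $8L$, during the last $16L$ meta-rounds. By sparsity there are at most $7s\cdot16L$ of these.

Now let $j\ge2$. By minimality, $r(u_0)\ge2A$ for some $u_0\in[t-4A,t]$. Consider the window $[u_0-4A,u_0]$, on which $r<4A$. If the checkpoint exists and has $r\ge A$ throughout the window, it was raised there by at least $2A$ in total. Otherwise the window contains a last $u_1$ with $r(u_1)<A$, since new checkpoints start below $A$. Then $r(u_1+1)<A+L$, so from meta-round $u_1+1$ on it was raised by at least $A-L\ge A/2$.

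In both cases, the checkpoint was raised from a lifetime in $[A,4A)$ in at least $A/(2L)$ of the last $8A$ meta-rounds. Such a raise requires a request with value in $[A/2,4A)$, and a meta-round has at most $6s$ of those. So scale $j$ has at most $8A\cdot6s\cdot2L/A=96sL$ checkpoints.
\end{proof}

\begin{lemma}\label{lem:sound}
With probability at least $1-1/n$, every common checkpoint of depth $d$ holds, on both sides, the true state of $\Pi$ after $d$ blocks.
\end{lemma}
\begin{proof}
When Alice draws the seed of an attempt, the at most $2qs_0$ proposals decoded by the parties in earlier attempts of that meta-round are already fixed. Take the field to be a large enough polynomial in $n$. By a union bound, with probability at least $1-1/n$ no seed causes a collision between two different pairs (parent label, block) among those proposals.

Assume this, and suppose both parties create the same label. It contains Alice's true seed, so they used the same parent label and the same block. The parent was common, and by induction it held the true states. Each party checked its own bits of the block, so the block is the true continuation.
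\end{proof}

From now on we assume that no such collision occurs. A meta-round is \emph{good} if its error rate is at most $\frac12-2\eps$. It is \emph{late} if at least $\eps T$ good meta-rounds precede it. At most $2\eps T$ good meta-rounds are not late.

\begin{lemma}\label{lem:progress}
In every good meta-round, the parties create a common child of a deepest common checkpoint. At the start of every late meta-round, they hold a common final checkpoint.
\end{lemma}
\begin{proof}
Since $(1-1/q)(\frac12-\eps)>\frac12-2\eps$, a good meta-round contains two attempts with error rate at most $\frac12-\eps$. Both parties obtain the true proposal from the first and the true seed from the second. So both carry out the true requests and create the same child of the parent.

We claim that $g_{t+1}\ge g_t$ always, and that $g_{t+1}\ge g_t+1$ if meta-round $t$ is good. Raising lifetimes and adding checkpoints cannot make a secured value unsecured. Passing from $t$ to $t+1$ shifts every interval one unit to the left. This preserves validity and coverage, and only intervals lying entirely below zero are deleted. This proves the first part of the claim.

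In a good meta-round, consider $g=g_t+1$ just before the shift. Each greedily chosen interval has become $[l_i+L/2,v_i']$ with $v_i'\ge v_i+L$. These intervals are valid, and they cover all integers from $3L/2$ on. The new child is deeper than the checkpoint that covered $0$ for $g_t$. Its interval therefore has left end at most $0$, so it is valid and contains $[0,2L]$. Hence $g_t+1$ is secured.

In a late meta-round we thus have $g_t\ge\eps T$. By~\eqref{eq:depth}, some common checkpoint has depth at least $\eps T-2T/L\ge\eps T/2\ge n/\ell$.
\end{proof}

\section{Proving the End Results}\label{sec:end}

The hard protocol for Theorem~\ref{thm:lower} is \emph{pointer chasing}. Let $f_1,\dots,f_k$ be functions from $\{0,1\}^m$ to itself. Alice holds those of odd index, and Bob holds the others. Put $p_0=0^m$ and $p_i=f_i(p_{i-1})$. In $\Pi$ the owners announce $p_1,\dots,p_k$ bit by bit, while the other party sends zeros. This takes $n=2km$ rounds and memory $2m$, and the outcome for both parties is $p_k$. We need the following standard form of the bound of Nisan and Wigderson~\cite{NW93}.

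\begin{lemma}\label{lem:pointer}
Let the $f_i$ be independent and uniform. Consider a protocol with $k-1$ exchanges of $B$ bits each. Any list of $S$ values determined by its transcript contains $p_k$ with probability at most $S2^{-m}+k\gamma$, where $\gamma=\sqrt{k(B+m)/2^m}$.
\end{lemma}
\begin{proof}
Fix the coins. Let $Y_i$ consist of the first $i$ exchanges and $p_1,\dots,p_i$. Given $Y_i$, the two inputs are independent. Let $\delta_i$ be the expected total variation distance between the law of $p_{i+1}$ given $Y_i$ and the uniform law. Then $\delta_0=0$, and it suffices to show that $\delta_{i+1}\le\delta_i+\gamma$.

Say Bob holds $f_{i+2}$, and let $V$ be his message in exchange $i+1$. Let $\varphi(p)\in[0,1]$ be the distance from uniform of the law of $f_{i+2}(p)$ given $(Y_i,V)$. Given $Y_i$, Bob's input and $V$ are independent of Alice's message and of $p_{i+1}$. Therefore
\[
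\delta_{i+1}=\E\,\varphi(p_{i+1})\le\delta_i+2^{-m}\sum_p\E\,\varphi(p).
\]
The values $f_{i+2}(p)$ are independent, so $\sum_pI(f_{i+2}(p);Y_i,V)\le H(Y_i,V)\le k(B+m)$. By the inequalities of Pinsker and Jensen, the last term in the display is at most $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We take $c\le1$, so the bound is trivial unless $R\le n$. Pass to the duplex form of $\Pi'$. With the enlarged alphabet, $N\log|\Sigma|\le2Rn$ and $N|\Sigma|\le n^4$.

The hypotheses force $m\ge1000$. So $b=\lfloor m/20\rfloor$ satisfies $b\ge m/21$ and $b\ge\max\{24,\log(N|\Sigma|)\}$. Choose $C=2^D$ with $2^{17}R\le C<2^{18}R$, and let $w$ and $J$ be as in Theorem~\ref{thm:speedup}.

No noiseless protocol with $k-2$ exchanges of $B=2^{10b}\le2^{m/2}$ bits lets Alice find, with probability $1/4$ on every input, a list of at most $2^{m/4}$ values that contains $p_k$. Indeed, she could send the list in one more exchange. Lemma~\ref{lem:pointer} then bounds her success probability by $2^{-3m/4}+2n^{3/2}2^{-m/4}<1/4$. We use this fact twice.

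First, Observation~\ref{obs:chunk} generates an error-free execution of $\Pi'$ in $\lceil N/w\rceil$ exchanges. By Observation~\ref{obs:product}, Alice can sample her output from her input and view. Hence $N/w>k-2\ge k/2$.

Second, $w\ge m/(42\log|\Sigma|)$ gives $N/w\le168Rk$, and so $200N/(Cw)\le k/2\le k-2$. Suppose~\eqref{eq:hyp} held. Then Theorem~\ref{thm:speedup} would generate an execution with at most $\rho N$ errors, up to distance $1/4$, within $k-2$ exchanges. Alice would succeed with probability at least $\frac12-\frac14$, which is impossible.

So~\eqref{eq:hyp} fails, and $k/2<(1000C/\rho)^{DJ}$. We have $D=O(\log R)$, $\log(1000C/\rho)=O(\log(R/\rho))$ and $\log(k/2)\ge\frac13\log(n/m)$. Therefore
\[
\frac{64M}{b}+1\ \ge\ J\ =\ \Omega\!\left(\frac{\log(n/m)}{\log R\cdot\log(R/\rho)}\right).
\]
Since $m/21\le b\le m$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
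We prove the theorem with $4\eps$ in place of $\eps$. The scheme of Section~\ref{sec:scheme} has $T\cdot O(\ell)=O(n)$ rounds. By Lemma~\ref{lem:table}, a table takes $O(m\log T)=O(m\log\frac nm)$ bits. The data of the current meta-round take $O(\ell)$ bits, which is also $O(m\log\frac nm)$ for $\log n\le m\le n/2$. It remains to describe the outputs. They will be correct whenever there is no hash collision in the sense of Lemma~\ref{lem:sound}.

\paragraph{List decoding.}
At error rate $\frac12-4\eps$, at least $4\eps T$ meta-rounds are good. So at least $2\eps T$ are good and late. By Lemmas~\ref{lem:sound} and~\ref{lem:progress}, in each of these a party creates a final checkpoint that holds its true outcome. It creates at most $sT$ checkpoints in all.

The party feeds the states of the final checkpoints it creates to the algorithm of Misra and Gries~\cite{MG82}. With $a$ counters, this algorithm retains every item that makes up more than a $1/(a+1)$ fraction of its input. For $a=\lceil s/\eps\rceil$, the retained states include the outcome. This takes $O(m)$ further bits and proves~(B).

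\paragraph{Unique decoding.}
In each meta-round, each party also encodes its list of labels by a code of relative distance $1-\eps$ over a constant-size alphabet. It attaches one symbol of the codeword to each of its transmissions. The receiver finds a nearest codeword, at relative distance $\Delta$. If the decoded list contains the label of one of its own final checkpoints, it votes for the state of one such checkpoint with weight $\max\{0,1-2\Delta\}$. Both parties use their tables from the start of the meta-round.

Fix a party. Let the \emph{score} of a meta-round be the weight of its vote, counted positively if the vote is for the true outcome and negatively otherwise. Without a vote the score is zero. Let $\eta$ be the error rate of the meta-round, so that at most a $2\eta$ fraction of the codeword is corrupted. There are three cases.
\begin{itemize}
\item The meta-round is late. If the codeword is decoded correctly, the score is at least $1-4\eta$, by Lemmas~\ref{lem:sound} and~\ref{lem:progress}. Otherwise $4\eta\ge1-\eps$ and $\Delta\ge1-\eps-2\eta$, so the score is at least $1-4\eta-2\eps$.
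\item The meta-round is neither late nor good. Its score is at least $-1\ge1-4\eta-8\eps$.
\item The meta-round is good but not late. Its score is at least $-1\ge(1-4\eta)-2$, and there are at most $2\eps T$ such meta-rounds.
\end{itemize}
At overall error rate $\rho\le\frac14-4\eps$, the total score is at least $T(1-4\rho-12\eps)>0$. The true outcome thus has a strict majority of the weight.

All weights are multiples of the reciprocal of the code length, so a vote can be treated as a number of unit votes. The algorithm of~\cite{MG82} with a single counter then finds the majority using $O(m)$ bits. This proves~(A).
\end{proof}

\end{document}
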